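\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Long arithmetic progressions in sets of common differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

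\begin{abstract}
For $A\subseteq\{1,\ldots,N\}$, let $D_k(A)$ be the set of common differences of the $k$-term arithmetic progressions in $A$. We show that if $A$ has fixed positive density and $N$ is large, then $D_k(A)$ contains an arithmetic progression of length at least
\[\exp((\log N)^{c_k}).\]
This improves the bound $(\log\log N)^c$ obtained by Candela for $k=3$, and by a construction of Ruzsa it is optimal apart from the value of $c_k>0$. The result follows from an almost-periodicity theorem for multiple correlation sequences, which also covers multidimensional and polynomial patterns.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For $A\subseteq[N]=\{1,\ldots,N\}$ and $k\ge2$, put
\[D_k(A)=\{d\ge1\colon x,x+d,\ldots,x+(k-1)d\in A\text{ for some }x\}.\]
Let $L_k(N,\alpha)$ be the largest $L$ such that $D_k(A)$ contains an $L$-term arithmetic progression whenever $|A|\ge\alpha N$. We think of $\alpha$ as fixed. The case $k=2$ is the problem of finding progressions in $A-A$. Here Bourgain \cite{Bou90} proved that $L_2(N,\alpha)\ge\exp((\log N)^{1/3-o(1)})$, and Green \cite{Gre02} improved this to
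\[L_2(N,\alpha)\ge\exp(\Omega_\alpha((\log N)^{1/2})).\]
Croot, {\L}aba, and Sisask \cite{CLS13} later derived Green's bound from the $L^p$-almost-periodicity of convolutions. In the other direction, the symmetric niveau sets of Ruzsa \cite{Ruz91} show that for $\alpha<1/2$ and $N$ prime,
\begin{equation}\label{eq:ruzsa}
L_k(N,\alpha)\le L_2(N,\alpha)\le\exp((\log N)^{2/3+o(1)}).
\end{equation}

For $k\ge3$, the theorems of Szemer\'edi \cite{Sze75} and Varnavides \cite{Var59} show that $D_k(A)$ has positive density. A second application of Szemer\'edi's theorem then shows that $L_k(N,\alpha)\to\infty$, at a very slow rate. Candela \cite{Can10} used quadratic Fourier analysis to prove
\[L_3(N,\alpha)\gg_\alpha(\log\log N)^{c(\alpha)}.\]
We are not aware of a later improvement, or of any bound for $k\ge4$ that goes beyond the double use of Szemer\'edi's theorem.

We prove a bound of Bourgain's shape for every $k$.

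\begin{theorem}\label{thm:main}
Fix $k\ge3$. There is $c_k>0$ such that for all $\alpha\in(0,1]$ and $N\ge N_0(k,\alpha)$,
\[L_k(N,\alpha)\ge\exp((\log N)^{c_k}).\]
\end{theorem}

\begin{remark}
By \eqref{eq:ruzsa}, only the value of $c_k$ can be improved; we have not tried to optimize it. The proof applies to every $A\subseteq[N]$ containing at least $N^2(\log N)^{-c_k}$ progressions of length $k$. By the recent quasipolynomial bounds in Szemer\'edi's theorem \cite{OAI26} and Varnavides's argument, this includes all sets of density at least $\exp(-(\log\log N)^{c_k'})$.
\end{remark}

Theorem~\ref{thm:main} is a consequence of a statement about multiple correlation sequences. Let $(T^u)_{u\in\Z^m}$ be a measure-preserving action on a probability space, let $f_0,\ldots,f_k$ be measurable functions with values in $[-1,1]$, and let $P_1,\ldots,P_k\colon\Z\to\Z^m$ be polynomial maps of degree at most $b$. Set
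\begin{equation}\label{eq:corr}
F(n)=\int f_0\cdot T^{P_1(n)}f_1\cdots T^{P_k(n)}f_k\,d\mu.
\end{equation}
Frantzikinakis \cite{Fra15}, following Bergelson, Host, and Kra \cite{BHK05}, showed that $F$ is a nilsequence up to an error which is small in mean square. We need to control $F$ at every point of a long progression.

\begin{theorem}\label{thm:ap}
There is $C=C(k,b)$ such that the following holds. Let $F$ be as in \eqref{eq:corr}, let $p\ge2$ and $N\ge\exp(p^C)$, and let $1\le L\le N^{1/p^C}$ be an integer. Then all but at most $e^{-p}N$ of the integers $n\in[N]$ lie in an $L$-term arithmetic progression $\cP\subseteq[N]$ such that
\[\#\{n'\in\cP\colon|F(n')-F(n)|>1/p\}<e^{-p}L.\]
In particular, if $p=(\log N)^{1/(C+1)}\ge2$ and $L=\lfloor e^p\rfloor$, then $|F(n')-F(n)|\le1/p$ for all $n'\in\cP$.
\end{theorem}

This gives the same bound for all the patterns in the multidimensional polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL96}.

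\begin{corollary}\label{cor:BL}
There is $c=c(k,b)>0$ such that the following holds. Let $A\subseteq\Z^m$ have positive upper Banach density, and let $P_1,\ldots,P_k\colon\Z\to\Z^m$ be polynomial maps of degree at most $b$ which vanish at $0$. For all sufficiently large $N$, the set
\[\{n\in[N]\colon x,x+P_1(n),\ldots,x+P_k(n)\in A\text{ for some }x\}\]
contains an arithmetic progression of length at least $\exp((\log N)^c)$.
\end{corollary}

The only property of \eqref{eq:corr} that we use is the following one.

\begin{definition}\label{def:class}
Let $\cF_0$ be the set of constant functions $\Z\to[-1,1]$. For $s\ge1$, let $\cF_s$ be the set of functions $F(n)=\langle w,v(n)\rangle$, where $w$ and the $v(n)$ lie in the unit ball of a real Hilbert space and, for every $h\in\Z$, the function $n\mapsto\langle v(n+h),v(n)\rangle$ lies in $\cF_{s-1}$.
\end{definition}

A \emph{test} of degree $s$ and size $p$ is a $[0,1]$-valued nilsequence of degree at most $s$ and dimension at most $p$, whose complexity and Lipschitz norm are at most $e^p$ (see Appendix~\ref{sec:conv}). Our main technical result says that if a level set of some $F\in\cF_s$ favors one weight over another, then so does a single test.

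\begin{proposition}\label{prop:key}
Fix $s\ge0$. There is $C=C(s)$ such that the following holds. Let $F\in\cF_s$, $S\subseteq\R$, $p\ge2$, and $N\ge\exp(p^C)$. Suppose that $f_+,f_-\colon[N]\to[0,1]$ satisfy
\[\E_{n\in[N]}f_+(n)\one_{F(n)\in S}\ge4^s\,\E_{n\in[N]}f_-(n)\one_{F(n)\in S+[-1/p,1/p]}+e^{-p}.\]
Then there is a test $\Theta$ of degree $s$ and size $p^C$ such that
\[\E_{n\in[N]}(f_+(n)-f_-(n))\Theta(n)\ge\exp(-p^C).\]
\end{proposition}

\subsection{Proof outline}
To control $F$ on a whole progression of length $e^p$, one needs to understand it outside a set of density about $e^{-p}$. Iterating the inverse theorem of Leng, Sah, and Sawhney \cite{LSSb} to this accuracy produces $\exp(p^{O(1)})$ nilsequences. The available recurrence theorems make only $(\log N)^c$ nilsequences simultaneously almost constant on a progression. That approach therefore stops at $p=(\log\log N)^c$. For convolutions one can instead sample a few characters from an absolutely convergent Fourier expansion \cite{CLS13}, but the natural higher-order analogue of this expansion fails, as shown by Bri\"et and Green \cite{BG22}.

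We sample the vectors $v(y)$ of Definition~\ref{def:class}. Except with probability about $e^{-p}$, the value $F(n)$ is close to a combination of $p^{O(1)}$ inner products $\langle v(y_i),v(n)\rangle$, where the $y_i$ are drawn from certain sets of density about $e^{-p}$ or more. Once the differences $y_i-n$ are fixed, this combination is a multiple of a function in $\cF_{s-1}$, and we can use induction. The cost is that both weights are multiplied by a sparse factor $J(n+h)$, and that the resulting test depends on the shift $h$.

Both effects are removed by Proposition~\ref{prop:shift}. This is a version, on intervals and with a crude constant, of the shift-comparison theorem in OpenAI's work on Szemer\'edi's theorem \cite{OAI26}. The two-stage strategy for proving it is also from that work. First, the top-degree frequencies are removed using the inverse theorem and Leng's equidistribution theory \cite{Len23}. Then the remaining convolution is treated by the sifting and positivity arguments of Kelley and Meka \cite{KM23}, in the Bohr set form of Bloom and Sisask \cite{BS23}. We claim no novelty for Proposition~\ref{prop:shift}, but we give a complete proof of the form that we use.

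Finally, we apply Proposition~\ref{prop:key} with $f_-$ the indicator function of the set where $F$ is far from a given value, and with $f_+\le e^{-p}$. The resulting test is almost constant on long progressions, and one of these progressions must nearly avoid the support of $f_-$.

\subsection*{Notation}
We write $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from a real number $x$ to $\Z$. Functions on $[N]$ are extended by zero, and $\E_n$ means $\E_{n\in[N]}$. Constants implied by $O(\cdot)$ and $\ll$ may depend on the degree. When a parameter $p\ge2$ is present, $X\lesssim Y$ and $Y\gtrsim X$ mean that $0\le X\le\exp(p^{O(1)})Y$. We say that $N$ is \emph{large} if $N\ge\exp(p^C)$ for a sufficiently large $C$ depending only on the degree. These conventions are unaffected if $p$ is replaced by $p^{O(1)}$ a bounded number of times.

\subsection{Organization of the paper}
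Section~\ref{sec:level} derives Proposition~\ref{prop:key} from Proposition~\ref{prop:shift}, and Section~\ref{sec:deduce} deduces the main results. Proposition~\ref{prop:shift} is proved in Sections~\ref{sec:lower} and~\ref{sec:bohr}. Appendix~\ref{sec:conv} states the results on nilsequences that we quote, and Appendix~\ref{sec:deferred} contains two deferred proofs.

\section{Comparing weights on level sets of correlation sequences}\label{sec:level}

The following proposition supplies the inductive step.

\begin{proposition}\label{prop:shift}
Let $s\ge1$ and $p\ge2$, let $N$ be large, and let $f_+,f_-,J\colon[N]\to[0,1]$. Suppose that for at least $e^{-p}N$ integers $h$ there is a test $\Theta_h$ of degree $s-1$ and size $p$ with
\[\E_n(f_+-4f_-)(n)J(n+h)\Theta_h(n)\ge e^{-p}.\]
Then there is a test $\Theta$ of degree $s$ and size $p^{O(1)}$ with $\E_n(f_+-f_-)(n)\Theta(n)\gtrsim1$.
\end{proposition}

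Two properties of $\cF_s$ follow by induction on $s$. First, $\cF_s\subseteq\cF_{s+1}$. Second, if $F_i\in\cF_s$ and $\sum_i|c_i|\le1$, then $\sum_ic_iF_i\in\cF_s$; to see this, take $v=\bigoplus_i|c_i|^{1/2}v_i$ and $w=\bigoplus_i\operatorname{sgn}(c_i)|c_i|^{1/2}w_i$.

We also need a sampling lemma, which combines a standard energy decrement with Hoeffding's inequality.

\begin{lemma}\label{lem:sample}
Let $w,v(1),\ldots,v(N)$ lie in the unit ball of a real Hilbert space, and let $\eps,\eta\in(0,1/2)$. There are $1\le m\ll\eps^{-4}\log(2/\eta)$, sets $Y_1,\ldots,Y_m\subseteq[N]$ of size at least $\eta N$, and reals $c_i$ with $\sum_i|c_i|\le1/\eps$ such that, for independent and uniform $n\in[N]$ and $y_i\in Y_i$,
\[\Pb\Big[\Big|\langle w,v(n)\rangle-\sum_{i=1}^mc_i\langle v(y_i),v(n)\rangle\Big|>2\eps\Big]\le3\eta.\]
\end{lemma}

\begin{proof}
Put $w_0=w$. Suppose that for some sign $\sigma_j$ the set $Y^{(j)}=\{y\in[N]\colon\sigma_j\langle w_j,v(y)\rangle>\eps\}$ has at least $\eta N$ elements. We then put $w_{j+1}=w_j-\sigma_j\eps\,\E_{y\in Y^{(j)}}v(y)$, so that
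\[\langle w_{j+1},w_{j+1}\rangle\le\langle w_j,w_j\rangle-2\eps^2+\eps^2.\]
The process stops after $l\le\eps^{-2}$ steps. For all but at most $2\eta N$ values of $n$ we then have
\[\Big|\langle w,v(n)\rangle-\eps\sum_{j<l}\sigma_j\E_{y\in Y^{(j)}}\langle v(y),v(n)\rangle\Big|\le\eps.\]
If $l=0$, take $m=1$, $Y_1=[N]$, and $c_1=0$. Otherwise replace each of the $l$ averages by the mean of $m_0=\lceil2\eps^{-2}\log(2/\eta)\rceil$ independent samples. For fixed $n$ this gives a sum of $m=lm_0$ independent terms, each bounded by $\eps/m_0$. By Hoeffding's inequality, it differs from its mean by more than $\eps$ with probability at most $2\exp(-m_0/(2l))\le\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key} given Proposition~\ref{prop:shift}]
We induct on $s$. If $s=0$, then $F$ is a constant, which must lie in $S$, and we take $\Theta=1$. Now let $s\ge1$ and write $F(n)=\langle w,v(n)\rangle$ as in Definition~\ref{def:class}.

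\medskip\noindent\textbf{Step 1: Sampling.}
Apply Lemma~\ref{lem:sample} with $\eps=1/(6p)$ and $\eta=e^{-p}/(12\cdot4^s)$, so that $m\ll p^5$. Put
\[F_y(n)=\sum_{i=1}^mc_i\langle v(y_i),v(n)\rangle,\qquad\Psi(n,t)=f_+(n)\one_{t\in S'}-4^sf_-(n)\one_{t\in S''},\]
where $S'=S+[-2\eps,2\eps]$ and $S''=S+[-4\eps,4\eps]$. Suppose that $|F(n)-F_y(n)|\le2\eps$. Then $F(n)\in S$ implies $F_y(n)\in S'$, and $F_y(n)\in S''$ implies $F(n)\in S+[-1/p,1/p]$. The hypothesis therefore gives
\[\E_{n,y}\Psi(n,F_y(n))\ge e^{-p}-3\eta(1+4^s)\ge e^{-p}/2.\]
Since $\eta^m\gtrsim1$, we obtain
\[\sum_{n\in[N]}\sum_{y\in\Z^m}\Psi(n,F_y(n))\prod_{i=1}^m\one_{Y_i}(y_i)\gtrsim N^{m+1}.\]

\medskip\noindent\textbf{Step 2: Fixing the differences.}
Substitute $y_i=n+h+u_i$, where $u_1=0$. Only $|h|,|u_i|<N$ contribute. By the pigeonhole principle we may fix $u_2,\ldots,u_m$ so that
\[\sum_{|h|<N}\E_nJ(n+h)\Psi(n,F^{(h)}(n))\gtrsim N,\]
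where
\[J(x)=\prod_{i=1}^m\one_{Y_i}(x+u_i),\qquad F^{(h)}(n)=\sum_{i=1}^mc_i\langle v(n+h+u_i),v(n)\rangle.\]
Note that $J$ is supported on $[N]$. As $\Psi\le1$, there are $\gtrsim N$ values of $h$ for which
\[\E_nJ(n+h)\Psi(n,F^{(h)}(n))\gtrsim1.\]

\medskip\noindent\textbf{Step 3: Induction.}
We have $\eps F^{(h)}\in\cF_{s-1}$ and $\eps S''=\eps S'+[-2\eps^2,2\eps^2]$. For each of the above $h$, apply the inductive hypothesis, with parameter $p^{O(1)}$, to the function $\eps F^{(h)}$, the set $\eps S'$, and the weights $\frac14f_+J(\cdot+h)$ and $f_-J(\cdot+h)$. It gives a test $\Theta_h$ of degree $s-1$ and size $p^{O(1)}$ with
\[\E_n(\tfrac14f_+-f_-)(n)J(n+h)\Theta_h(n)\gtrsim1.\]
Proposition~\ref{prop:shift} now gives the required test.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:ap} given Proposition~\ref{prop:key}}\label{sec:deduce}

The next lemma is an instance of Bergelson's PET induction \cite{Ber87}. It is proved in Appendix~\ref{sec:deferred}.

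\begin{lemma}\label{lem:pet}
There is $s=s(k,b)\ge1$ such that every sequence \eqref{eq:corr} lies in $\cF_s$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ap}]
Call $n\in[N]$ \emph{bad} if it lies in no progression of the required kind, and suppose that more than $e^{-p}N$ integers are bad. Cover $[-1,1]$ by at most $5p$ intervals of length $1/(2p)$. For one of these intervals $S$, the set $E$ of bad $n$ with $F(n)\in S$ has size at least $e^{-p}N/(5p)$. Put
\[E'=\{n\in[N]\colon F(n)\notin S+[-1/(2p),1/(2p)]\},\qquad f_+=e^{-p}\one_E,\qquad f_-=\one_{E'}.\]
The hypothesis of Proposition~\ref{prop:key} holds with $4p$ in place of $p$, because the term involving $f_-$ vanishes. By Lemma~\ref{lem:pet} we obtain a test $\Theta$ of size $q=p^{O(1)}$ with
\begin{equation}\label{eq:gain}
\E_n(f_+-f_-)(n)\Theta(n)\ge e^{-q}.
\end{equation}

By Theorem~\ref{thm:schmidt} there are $\kappa=p^{-O(1)}$ and a partition of $[N]$ into at most $2N^{1-\kappa}$ progressions, on each of which $\Theta$ varies by $\lesssim N^{-\kappa}$. Cut these into progressions of length exactly $L$, discarding at most $2LN^{1-\kappa}$ integers. On each piece, replace $\Theta$ by one of its values there. If $C$ is large enough, then $L\le N^{\kappa/2}$ and these operations change the left side of \eqref{eq:gain} by at most $e^{-q}/2$.

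Since $\Theta\ge0$, some piece $\cP$ has $\sum_{n\in\cP}(f_+-f_-)(n)>0$. In other words,
\[|\cP\cap E'|<e^{-p}|\cP\cap E|\le e^{-p}L.\]
In particular $\cP$ contains some $n\in E$. Every $n'\in\cP\setminus E'$ satisfies $|F(n')-F(n)|\le1/p$, so $n$ is not bad. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:BL}]
Let $p=(\log N)^{1/(C+1)}$, with $C$ as in Theorem~\ref{thm:ap}. Suppose that $F$ has the form \eqref{eq:corr} and that $\E_nF(n)\ge3/p$. Then $F(n)>1/p$ for at least $2N/p>e^{-p}N$ values of $n\in[N]$. By Theorem~\ref{thm:ap}, $F$ is positive on a progression in $[N]$ of length $\lfloor e^p\rfloor$. So both results hold with any exponent less than $1/(C+1)$, once we exhibit a suitable $F$.

For Theorem~\ref{thm:main}, regard $A$ as a subset of $\Z/2N\Z$ and take
\[F(d)=\E_{x\in\Z/2N\Z}\prod_{j=0}^{k-1}\one_A(x+jd).\]
If $x,x',d\in[N]$ and $x+d\equiv x'\pmod{2N}$, then $x+d=x'$. Thus for $d\in[N]$, the number $2NF(d)$ counts the $k$-term progressions of integers in $A$ with difference $d$. By \cite{Sze75,Var59} we have $\E_{d\in[N]}F(d)\gg_{k,\alpha}1$ once $N$ is large in terms of $k$ and $\alpha$.

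For Corollary~\ref{cor:BL}, Furstenberg's correspondence principle gives a $\Z^m$-system and a set $B$ of positive measure such that $n$ lies in the set in question whenever
\[F(n)=\mu(B\cap T^{-P_1(n)}B\cap\cdots\cap T^{-P_k(n)}B)>0.\]
The Bergelson--Leibman theorem \cite{BL96} states that $\liminf_{N\to\infty}\E_{n\in[N]}F(n)>0$.
\end{proof}

\section{Lowering the degree of tests which depend on a shift}\label{sec:lower}

Proposition~\ref{prop:shift} follows from two lemmas. The first is proved in this section and the second in Section~\ref{sec:bohr}.

\begin{lemma}\label{lem:lower}
Let $r\ge1$ and $p\ge2$, let $N$ be large, and let $\nu,J\colon[N]\to[-1,1]$. Let $H$ be a set of at least $e^{-p}N$ integers, and suppose that for each $h\in H$ there is a test $\Theta_h$ of degree $r$ and size $p$ with
\[\E_n\nu(n)J(n+h)\Theta_h(n)\ge e^{-p}.\]
Then there are tests $U,U'$ of degree $r+1$ and, for $\gtrsim N$ values of $h$, tests $\Theta_h'$ of degree $r-1$, all of size $p^{O(1)}$, such that
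\[\E_n(\nu U)(n)\,(JU')(n+h)\,\Theta_h'(n)\gtrsim1.\]
\end{lemma}

\begin{lemma}\label{lem:bohr}
Let $Z=\Z/N'\Z$ and $p\ge2$, and suppose that $f_+,f_-,A,B\colon Z\to[0,1]$ satisfy
\[\E_{x,z\in Z}(f_+-4f_-)(z)A(x+z)B(x)\ge e^{-p}.\]
Then there is an $N'$-periodic test $\Theta$ of degree $1$ and size $p^{O(1)}$ with $\E_{z\in Z}(f_+-f_-)(z)\Theta(z)\gtrsim1$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
Start with $\nu=\frac14f_+-f_-$ and apply Lemma~\ref{lem:lower} for $r=s-1,\ldots,1$, each time replacing $\nu,J$ by $\nu U,JU'$. Tests of degree $0$ are constants in $[0,1]$ and may be dropped. We are left with a test $U$ of degree $s$ and size $p^{O(1)}$, a function $J'\colon[N]\to[0,1]$, and a set $H\subseteq(-N,N)$ such that
\[\sum_{n,h}(f_+U-4f_-U)(n)J'(n+h)\one_H(h)\gtrsim N^2.\]
This sum is unchanged if all the functions are regarded as functions on $\Z/3N\Z$. Lemma~\ref{lem:bohr} gives a test $\Theta'$ of degree $1$ with $\E_n(f_+-f_-)(n)U(n)\Theta'(n)\gtrsim1$, and we take $\Theta=U\Theta'$.
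\end{proof}

For Lemma~\ref{lem:lower} we need the following fact: if a function with a vertical frequency has large mean along an orbit, then that frequency is determined by the remaining coordinates in a finite cover. Admissible integers $Q$ and the lattices $\Gamma_Q$ are defined in Appendix~\ref{sec:conv}, and the proof is in Appendix~\ref{sec:deferred}.

\begin{lemma}\label{lem:rigid}
Under the hypotheses of Theorem~\ref{thm:factor}, there is an admissible $Q_*\lesssim1$ with the following property. Let $Q$ be a positive multiple of $Q_*$ and let $0<\rho\le1$. Suppose that $n,n'\in I$ satisfy $n\equiv n'\pmod{Q^2}$ and $|n-n'|\le\rho N$, and that
\[g(n')=u\,t\,g(n)\lambda\qquad\text{with }|\log u|\le\rho,\quad t\in G_*,\quad\lambda\in\Gamma_Q.\]
Then $\|\chi(t)\|\lesssim\rho$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Note that $H\subseteq(-N,N)$. Write $\Theta_h(n)=\Phi_h(g_h(n)\Gamma)$. The nilmanifold $G/\Gamma$ also depends on $h$, but we suppress this in the notation. Put $I_h=[N]\cap([N]-h)$.

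\medskip\noindent\textbf{Step 1: Vertical Fourier expansion.}
The group $G_r$ is central. Mal'cev coordinates identify $G_r/(G_r\cap\Gamma)$ with $\T^m$ for some $m\le p$. This torus acts isometrically on $G/\Gamma$, and $t\in\T^m$ moves each point by at most $\max_i\|t_i\|$.

Average $\Phi_h$ over this action against a product of Fej\'er kernels of order $R=e^{O(p)}$. This changes $\Phi_h$ by $O(pe^pR^{-1/2})\le e^{-p}/2$, and it preserves the range $[0,1]$ and the Lipschitz bound. We may therefore assume that
\[\Phi_h=\sum_{\chi\in\Z^m,\ |\chi|_\infty\le R}\Phi_{h,\chi},\qquad\Phi_{h,\chi}(t\cdot y)=e(\chi\cdot t)\Phi_{h,\chi}(y),\]
and that $\sum_\chi c_{h,\chi}\ge e^{-p}/2$, where
\[c_{h,\chi}=\E_n\nu(n)J(n+h)\Phi_{h,\chi}(g_h(n)\Gamma).\]
Each $\Phi_{h,\chi}$ is $1$-bounded and has Lipschitz norm at most $e^p$. Put $\delta=e^{-p}(2R+1)^{-p}/8$ and $\Sigma_h=\{\chi\colon|c_{h,\chi}|\ge\delta\}$.

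\medskip\noindent\textbf{Step 2: A short list accounts for the large coefficients.}
Let $\delta'\gtrsim1$ be a parameter. Say that a pair of nilsequences $(\psi,\psi')$ \emph{covers} $(h,\chi)$ if
\begin{equation}\label{eq:cover}
\Big|\sum_{n\in I_h}\psi(n)\psi'(n+h)\Phi_{h,\chi}(g_h(n)\Gamma)\Big|\ge\delta'N.
\end{equation}
Given a list of pairs, call $h\in H$ \emph{good} if for every $\chi\in\Sigma_h$ some pair in the list covers $(h,\chi)$. We claim that for suitable $\delta'$ there is a list of $\lesssim1$ pairs, of degree $r+1$ and size $p^{O(1)}$, for which at least half of $H$ is good.

We build the list greedily. Suppose that the set $H'$ of $h\in H$ which are not yet good has size at least $|H|/2$. For $h\in H'$ choose $\chi_h\in\Sigma_h$ with $(h,\chi_h)$ not yet covered, and a unimodular $\zeta_h$ with $\zeta_hc_{h,\chi_h}\ge\delta$. For $f,f'\colon[N]\to\mathbb C$ put
\[\cB(f,f')=\frac1N\sum_{h\in H'}\zeta_h\,\E_nf(n)f'(n+h)\Phi_{h,\chi_h}(g_h(n)\Gamma).\]
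Then $\cB(\nu,J)\gtrsim1$.

We first observe that if $f,f'$ are $1$-bounded and $|\cB(f,f')|\gtrsim1$, then both have $U^{r+2}[N]$-norm $\gtrsim1$. Indeed, Theorem~\ref{thm:inverse}(ii) gives $\|ff'(\cdot+h)\|_{U^{r+1}[N]}\gtrsim1$ for $\gtrsim N$ values of $h$, while the Gowers--Cauchy--Schwarz inequality gives
\[\frac1N\sum_h\|ff'(\cdot+h)\|_{U^{r+1}[N]}^{2^{r+1}}\ll\|f\|_{U^{r+2}[N]}^{2^{r+1}}\|f'\|_{U^{r+2}[N]}^{2^{r+1}}.\]

We now pass to dual functions, a device known as stashing \cite{Man21}. We can write $\cB(f,J)=\E_nf(n)\mathcal D(n)$ with $\mathcal D\colon[N]\to\mathbb C$ $1$-bounded. By Cauchy--Schwarz,
\[\cB(\overline{\mathcal D},J)=\E_n|\mathcal D(n)|^2\ge|\cB(\nu,J)|^2\gtrsim1.\]
Hence $\|\mathcal D\|_{U^{r+2}[N]}\gtrsim1$, and Theorem~\ref{thm:inverse}(i) gives a nilsequence $\psi$ of degree $r+1$ and size $p^{O(1)}$ with $|\cB(\psi\one_{[N]},J)|\gtrsim1$. The same argument in the second variable gives $\psi'$ with $|\cB(\psi\one_{[N]},\psi'\one_{[N]})|\gtrsim1$.

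These bounds depend only on $p$ and $r$, and not on the current list. So $\delta'\gtrsim1$ can be fixed in advance in such a way that $(\psi,\psi')$ covers $(h,\chi_h)$ for $\gtrsim N$ values of $h\in H'$. Add this pair to the list. There are at most $2N(2R+1)^p$ pairs $(h,\chi)$ in all, so the process stops after $\lesssim1$ rounds. This proves the claim.

\medskip\noindent\textbf{Step 3: Averaging out the other frequencies.}
Fix a good $h$. Let $\{\chi_1,\ldots,\chi_l\}$ be a maximal subset of $\Sigma_h$ whose $2^l$ subset sums are distinct. The $\chi_i$ are nonzero, and $2^l\le(2lR+1)^p$, so $l\ll p^2$. By maximality, every element of $\Sigma_h$ is a combination of the $\chi_i$ with coefficients in $\{0,\pm1\}$.

Put $\sigma=\delta/(20(l+1))$. Let $K_0\colon\T\to[0,1]$ be a $\sigma^{-1}$-Lipschitz function which is $1$ for $\|x\|\le\sigma$ and $0$ for $\|x\|\ge2\sigma$. Put $K(t)=\prod_{i\le l}K_0(\chi_i\cdot t)$. The pigeonhole principle gives $\int_{\T^m}K\ge\sigma^l$. Define
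\[\Phi_h'(y)=\frac{\int\Phi_h(t\cdot y)K(t)\,dt}{\int K(t)\,dt}=\sum_\chi\mu_\chi\Phi_{h,\chi}(y).\]
This function takes values in $[0,1]$ and has Lipschitz norm at most $e^p$. We have $|\mu_\chi|\le1$ for all $\chi$, and $|\mu_\chi-1|\le4\pi l\sigma\le\delta$ for $\chi\in\Sigma_h$. Thus $|\mu_\chi-1||c_{h,\chi}|\le2\delta$ for all $\chi$, and so
\begin{equation}\label{eq:averaged}
\E_n\nu(n)J(n+h)\Phi_h'(g_h(n)\Gamma)\ge e^{-p}/4.
\end{equation}
By translating the kernel we also see that
\begin{equation}\label{eq:invariant}
|\Phi_h'(t\cdot y)-\Phi_h'(y)|\le\sigma^{-l-1}\sum_{i\le l}\|\chi_i\cdot t\|\lesssim\sum_{i\le l}\|\chi_i\cdot t\|.
\end{equation}

\medskip\noindent\textbf{Step 4: Eliminating the top coordinates.}
For $i\le l$, choose a pair in the list which covers $(h,\chi_i)$. Let $g^{(i)}$ and $\tilde g^{(i)}$ be its polynomial sequences, on nilmanifolds $G^{(i)}/\Gamma^{(i)}$ and $\tilde G^{(i)}/\tilde\Gamma^{(i)}$. By \eqref{eq:cover}, Lemma~\ref{lem:rigid} applies, with parameter $p^{O(1)}$, to the sequence
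\[n\mapsto(g^{(i)}(n),\tilde g^{(i)}(n+h),g_h(n))\in G^{(i)}\times\tilde G^{(i)}\times G,\]
the interval $I_h$, the central subgroup $\{1\}\times\{1\}\times G_r$, and the frequency $\chi_i$. Let $Q\lesssim1$ be a common multiple of the resulting $l$ integers $Q_*$ which is admissible for all the nilmanifolds involved.

There are $\lesssim1$ possibilities for $l$, the $l$ chosen pairs, and $Q$. Passing to a set of $\gtrsim N$ good values of $h$, we may assume that these data do not depend on $h$. Then neither do the orbits
\[x(n)=\Big((g^{(i)}(n)\Gamma_Q^{(i)})_{i\le l},\ \frac n{Q^2},\ \frac n{2N}\Big),\qquad\tilde x(n)=(\tilde g^{(i)}(n)\tilde\Gamma_Q^{(i)})_{i\le l},\]
where the last two coordinates of $x(n)$ lie in $\T$. Let $z_h(n)$ be the image of $g_h(n)$ in $G/G_r\Gamma_Q$. These three orbits lie on nilmanifolds of size $p^{O(1)}$, of degrees at most $r+1$, $r+1$, and $r-1$ respectively.

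Let $\rho>0$ be small; the implied constants in this paragraph do not depend on it. Suppose that $n,n'\in I_h$, and that the points $x(n),\tilde x(n+h),z_h(n)$ are within $\rho$ of $x(n'),\tilde x(n'+h),z_h(n')$ respectively. The last two coordinates of $x$ show that $n\equiv n'\pmod{Q^2}$ and $|n-n'|\lesssim\rho N$. By \eqref{eq:close} applied to $z_h$, we can write
\[g_h(n')=u\,t\,g_h(n)\lambda\qquad\text{with }|\log u|\lesssim\rho,\quad t\in G_r,\quad\lambda\in\Gamma_Q.\]
The same holds, without the factor $t$, for each $g^{(i)}(\cdot)$ and each $\tilde g^{(i)}(\cdot+h)$. Lemma~\ref{lem:rigid} gives $\|\chi_i\cdot t\|\lesssim\rho$ for all $i\le l$. By \eqref{eq:invariant} and the Lipschitz bound,
\[|\Phi_h'(g_h(n')\Gamma)-\Phi_h'(g_h(n)\Gamma)|\lesssim\rho.\]
Fix $\rho\gtrsim1$ so small that this argument applies and the last difference is at most $e^{-p}/8$.

Take partitions of unity at scale $\rho$ on the three nilmanifolds, as in Appendix~\ref{sec:conv}, and compose them with $x$, $\tilde x$, and $z_h$. This gives three families $\{U\}$, $\{U'\}$, and $\{\Theta'\}$, each consisting of $\lesssim1$ tests of size $p^{O(1)}$ which sum to $1$. The first two families do not depend on $h$. By the previous paragraph there are constants $a_{U,U',\Theta'}\in[0,1]$, depending on $h$, such that
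\[\Big|\Phi_h'(g_h(n)\Gamma)-\sum_{U,U',\Theta'}a_{U,U',\Theta'}U(n)U'(n+h)\Theta'(n)\Big|\le e^{-p}/8\qquad(n\in I_h).\]
Inserting this in \eqref{eq:averaged}, we find a triple with $\E_n(\nu U)(n)(JU')(n+h)\Theta'(n)\gtrsim1$. A last application of the pigeonhole principle makes $(U,U')$ the same for $\gtrsim N$ values of $h$.
\end{proof}

\section{Replacing a convolution by a Bohr set}\label{sec:bohr}

We use the conventions of \cite[Section~4]{SS16}. A \emph{Bohr set} in $Z$ of rank $d\ge1$ and radius $\rho\le1$ is a set
\[V=\{x\in Z\colon|\gamma_i(x)-1|\le\rho\text{ for }i\le d\},\]
where the $\gamma_i$ are characters. Its dilate $V_\delta$ has the same characters and radius $\delta\rho$. It is \emph{regular} if $\big||V_{1+\delta}|/|V|-1\big|\le12d|\delta|$ whenever $|\delta|\le1/(12d)$. Every Bohr set satisfies $|V|\ge(\rho/2\pi)^d|Z|$ and has a regular dilate $V_\delta$ with $\delta\in[1/2,1]$.

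We need the following special case of a theorem of Schoen and Sisask \cite[Theorem~5.4]{SS16}, which builds on the work of Croot and Sisask \cite{CS10}.

\begin{theorem}\label{thm:SS}
Let $V\subseteq Z$ be a regular Bohr set of rank $d$ and radius $\rho$, and let $K\ge10$. Let $S_1,S_2,E\subseteq Z$ be nonempty, with $|S_2+V|\le K|S_2|$ and $|S_1|\le|E|\le K|S_1|$. There is a Bohr set $V'\subseteq V$ of rank at most $d+(\log K)^{O(1)}$ and radius at least $\rho(dK)^{-O(1)}$ such that, for all $y\in V'$,
\[\big|\Pb_{u\in S_1,v\in S_2}[u-v+y\in E]-\Pb_{u\in S_1,v\in S_2}[u-v\in E]\big|\le1/100.\]
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:bohr}]
We may assume that $p$ is larger than an absolute constant, and $o(1)$ refers to the limit $p\to\infty$. Put $\phi=f_+-4f_-$, $\tau=\exp(-p^3)$, and $\lambda=1+10^{-6}$.

For each regular Bohr set $V$ of rank $d$, fix a regular dilate $V^\flat=V_\delta$ with $\tau/(2d)\le\delta\le\tau/d$. Translating $V$ by an element of $V^\flat+V^\flat$, or adding this whole set to $V$, changes it in $O(\tau|V|)$ points. Let $\omega_V$ be the law of $w-w'$, where $w,w'\in V^\flat$ are independent and uniform.

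\medskip\noindent\textbf{Step 1: An extremal configuration.}
Let $A,B\colon Z\to[0,1]$ now denote arbitrary functions supported on $V$, with means $\alpha,\beta$ on $V$. For $z\in Z$ put
\[\Lambda_{V,z}(A,B)=\E_{w\sim\omega_V}\phi(z+w)\frac1{|V|}\sum_xA(x+w)B(x).\]
Let $M(V)$ be the least $M\ge0$ such that $\Lambda_{V,z}(A,B)\le M(\alpha\beta)^{1/4}$ for all $z,A,B$. Since $\Lambda_{V,z}(A,B)\le(\alpha\beta)^{1/2}$, we have $M(V)\le1$. If $M(V)>0$, then by compactness equality holds for some $z,A,B$ with $(\alpha\beta)^{1/4}\ge M(V)$.

Let $C_0$ be a large absolute constant. Say that a regular Bohr set has \emph{level} $j\ge0$ if its rank is at most $1+jp^{C_0}$ and its radius is at least $\exp(-jp^{C_0})$. The set $Z$, defined by the trivial character, has level $0$, and $M(Z)\ge e^{-p}$ by hypothesis. Choose an integer $j$ and a set $V$ of level $j$ so that $\lambda^{-j}M(V)$ is maximal. Then $j\ll p$, $M(V)\ge e^{-p}$, and
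\begin{equation}\label{eq:maximal}
M(U)\le\lambda M(V)\qquad\text{for every }U\text{ of level }j+1.
\end{equation}
Fix $z,A,B$ attaining $M(V)$. Then $\alpha\beta\ge e^{-4p}$ and $\Lambda:=\Lambda_{V,z}(A,B)\ge e^{-2p}$. From now on we write
\[W=V^\flat,\quad W'=W^\flat,\quad\omega=\omega_V,\quad\int f=\frac1{|V|}\sum_{x\in Z}f(x),\quad f\circ f'(n)=\int f(\cdot+n)f'.\]

\medskip\noindent\textbf{Step 2: The extremal functions are evenly spread.}
Let $U\subseteq W'$ have level $j+1$. Put $a(x)=\alpha^{-1}\E_{u\in U}A(x+u)$ and $b(y)=\beta^{-1}\E_{u\in U}B(y+u)$. We claim that
\begin{equation}\label{eq:energy}
\int a^2\le1.01\qquad\text{and}\qquad\int b^2\le1.01.
\end{equation}

Let $\pi$ be the measure on pairs given by $\int f\,d\pi=|V|^{-1}\sum_x\E_{w\sim\omega}f(x,x-w)$. Both of its marginals are the measure $\int$. Put $A_x=\one_UA(x+\cdot)$ and $B_y=\one_UB(y+\cdot)$, so that
\[\Lambda_{U,z+x-y}(A_x,B_y)=\E_{w'\sim\omega_U,\,u\in U}\,\phi(z+x-y+w')A(x+u)B(y+u-w')\one_U(u-w').\]
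Given $X\subseteq Z$, multiply this by $\one_X(x)$ and integrate with respect to $\pi$. Dropping the factor $\one_U(u-w')$ costs $O(\tau)$. What remains is
\[\E_{w\sim\omega,\,w'\sim\omega_U}\phi(z+w+w')\,A^X\circ B(w+w'),\qquad\text{where }A^X(n)=A(n)\E_{u\in U}\one_X(n-u).\]
Since $w'\in W'$, this equals $\Lambda_{V,z}(A^X,B)+O(\tau)$. The means of $A_x$ and $B_y$ on $U$ are $\alpha a(x)$ and $\beta b(y)$, so \eqref{eq:maximal} gives
\begin{equation}\label{eq:local}
\Lambda_{V,z}(A^X,B)\le\lambda\Lambda\int\one_X(x)(a(x)b(y))^{1/4}\,d\pi+O(\tau).
\end{equation}
The same holds with the roles of $A$ and $B$ exchanged.

The functions $a,b$ have integral $1$ and are supported on $V^+=V+U$, where $\int\one_{V^+}=1+O(\tau)$. In particular $\int b^{1/2}\le1+O(\tau)$. Taking $X=Z$ in \eqref{eq:local} and using Cauchy--Schwarz, we get $\int a^{1/2}\ge\lambda^{-2}-o(1)$. Hence
\begin{equation}\label{eq:hellinger}
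\int_{V^+}(a^{1/2}-1)^2\le4\cdot10^{-6}+o(1).
\end{equation}

Next take $X=\{a>400\}$ and $Y=\{b>400\}$, and put $\theta=\int_Xa$ and $\theta'=\int_Yb$. The function $A-A^X$ takes values in $[0,1]$ and has mean $(1-\theta)\alpha$ on $V$. By the definition of $M(V)$,
\[\Lambda_{V,z}(A^X,B)\ge\Lambda-(1-\theta)^{1/4}\Lambda\ge\theta\Lambda/4.\]
For $x\in X$ we have
\[(a(x)b(y))^{1/4}\le\max(a(x),b(y))^{1/2}\le\big(a(x)\one_X(x)+b(y)\one_Y(y)\big)/20.\]
So \eqref{eq:local} gives $\theta/4\le\lambda(\theta+\theta')/20+O(\tau/\Lambda)$. Adding the corresponding inequality for $\theta'$ shows that $\theta+\theta'\ll\tau/\Lambda$. Therefore $\int_Xa^2\le\theta/\alpha=o(1)$. Outside $X$ we have $(a-1)^2\le441(a^{1/2}-1)^2$. By \eqref{eq:hellinger},
\[\int a^2\le1+\int_{V^+}(a-1)^2\le1+1764\cdot10^{-6}+o(1).\]
The argument for $b$ is the same, and \eqref{eq:energy} follows.

\medskip\noindent\textbf{Step 3: Sifting.}
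Let $m\in[10p,12p]$ be an even integer, and put $r=8m$ and $R_A=\alpha^{-2}A\circ A$. We claim that
\begin{equation}\label{eq:moment}
\E_\omega R_A^r\le1.08^r,
\end{equation}
and likewise for $B$. Suppose that \eqref{eq:moment} fails. Since $0\le R_A\le e^{4p}$ and $\tau e^{4pr}=o(1)$, regularity of $W$ gives some $t$ with
\[\E_{u\in t+W,\,v\in W'}R_A(u-v)^r\ge1.08^r-1.\]
Put $E=\{n\in t+W+W'\colon R_A(n)>1.05\}$ and $\Xi=1-100\cdot\one_{Z\setminus E}$. Then
\[\E_{u,v}R_A(u-v)^r\,\Xi(u-v)\ge1.08^r-1-100\cdot1.05^r\ge1.\]
Now expand the $r$th power, using
\[R_A(u-v)=\frac1{\alpha^2|V|}\sum_{x\in V+W'}A(x+u)A(x+v)\qquad\text{and}\qquad|V+W'|\le2|V|.\]
We find $x_1,\ldots,x_r$ such that $S=\prod_iA(x_i+\cdot)$ satisfies
\[\E_{u,v}S(u)S(v)\Xi(u-v)\ge\kappa:=(\alpha^2/2)^r\ge\exp(-O(p^2)).\]
By bilinearity, the same bound holds with $S(u)$ and $S(v)$ replaced by the indicator functions of some $S_1\subseteq t+W$ and $S_2\subseteq W'$. It follows that $|S_1|\ge\kappa|W|$, $|S_2|\ge\kappa|W'|$, and
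\begin{equation}\label{eq:sifted}
\Pb_{u\in S_1,v\in S_2}[u-v\in E]\ge0.99.
\end{equation}
In particular $|E|\ge0.99|S_1|$. Keeping only the best $\lceil|S_1|/2\rceil$ elements of $S_1$, we preserve \eqref{eq:sifted} and arrange that $\kappa|W|/2\le|S_1|\le|E|\le2|W|$.

Apply Theorem~\ref{thm:SS} to the Bohr set $(W')^\flat$ with $K=4/\kappa$. Let $U$ be a regular dilate, by a factor in $[1/4,1/2]$, of the resulting Bohr set. If $d\ll p^{C_0+1}$ is the rank of $V$, then $U$ has rank at most $d+p^{O(1)}$, and its radius is at least $d^{-O(1)}\exp(-O(p^3))$ times that of $V$. For suitable $C_0$, the set $U\subseteq W'$ therefore has level $j+1$. By \eqref{eq:sifted} and Theorem~\ref{thm:SS},
\[\E_{u\in S_1,v\in S_2}\E_{y,y'\in U}R_A(u-v+y-y')\ge0.98\cdot1.05>1.02.\]
On the other hand, $\E_{y,y'\in U}R_A(n+y-y')=a\circ a(n)\le\int a^2$ for every $n$. This contradicts \eqref{eq:energy}, and so \eqref{eq:moment} holds.

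\medskip\noindent\textbf{Step 4: Positivity.}
Put $A_0=A/\alpha-\one_V$ and $B_0=B/\beta-\one_V$. By regularity of $V$, on the support of $\omega$ we have
\[R_A=1+A_0\circ A_0+o(1),\qquad(\alpha\beta)^{-1}A\circ B=1+A_0\circ B_0+o(1).\]
For real $f,f'$ and $i\ge1$ there is the identity
\[\E_\omega(f\circ f')^i=\big\langle\E_{w\in W}f(\cdot+w)^{\otimes i},\ \E_{w\in W}f'(\cdot+w)^{\otimes i}\big\rangle,\]
where the inner product is taken with respect to the $i$-fold product of $\int$. Thus all moments of $A_0\circ A_0$ are nonnegative. By \eqref{eq:moment},
\[8^m\E_\omega(A_0\circ A_0)^m\le\binom rm\E_\omega(A_0\circ A_0)^m\le\E_\omega(1+A_0\circ A_0)^r\le1.085^{8m}\le2^m.\]
The same holds for $B_0$. The identity and Cauchy--Schwarz then give $\E_\omega(A_0\circ B_0)^m\le4^{-m}$.

Hence $0.4\alpha\beta\le A\circ B\le1.6\alpha\beta$ outside a set of $\omega$-measure at most $2^{-m}$. For $w$ outside that set,
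\[\phi(z+w)\,A\circ B(w)\le1.6\alpha\beta\,(f_+-f_-)(z+w).\]
It follows that
\[e^{-2p}\le\Lambda\le1.6\alpha\beta\,\E_{w\sim\omega}(f_+-f_-)(z+w)+3\cdot2^{-m}.\]
So there is $z'$ with $\E_{w\in W}(f_+-f_-)(z'+w)\ge e^{-2p}/2$.

\medskip\noindent\textbf{Step 5: Smoothing.}
The set $W$ has characters $\gamma_1,\ldots,\gamma_d$ with $d\le p^{O(1)}$, and radius $\rho\gtrsim1$. Hence $|W|\gtrsim|Z|$. Let $\vartheta$ be the continuous function which is $1$ on $[0,\rho]$, vanishes beyond $(1+\tau/d)\rho$, and is linear in between. Then
\[\Theta(n)=\vartheta\big(\max_{i\le d}|\gamma_i(n-z')-1|\big)\]
is a test of degree $1$ and size $p^{O(1)}$. By regularity it differs from $\one_{z'+W}$ at $O(\tau|W|)$ points of $Z$. This gives $\E_{n\in Z}(f_+-f_-)(n)\Theta(n)\gtrsim1$.
\end{proof}

\appendix

\section{Conventions and quoted results on nilsequences}\label{sec:conv}

We follow \cite{GT12,Len23}. A nilmanifold $G/\Gamma$ of degree $s$ comes with a filtration $G=G_1\supseteq\cdots\supseteq G_{s+1}=\{1\}$, an adapted Mal'cev basis $X_1,\ldots,X_d$, and the associated right-invariant metric $d_G$. Its complexity is the largest height of a structure constant of this basis. We say that it has \emph{size} $p$ if $d\le p$ and its complexity is at most $e^p$.

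A \emph{nilsequence of degree $s$ and size $p$} is a function $n\mapsto\Phi(g(n)\Gamma)$, where $G/\Gamma$ is such a nilmanifold, $g$ is a polynomial sequence, $|\Phi|\le1$, and $\|\Phi\|_{\mathrm{Lip}}\le e^p$. It is a \emph{test} if $\Phi$ takes values in $[0,1]$. Nilsequences of degree $0$ are constants. A product of $p^{O(1)}$ nilmanifolds, nilsequences, or tests of size $p^{O(1)}$ again has size $p^{O(1)}$.

Let $G/\Gamma$ have size $p$. We use the basis to regard $\log x$ as a vector in $\R^d$, with the maximum norm $|\cdot|$. We need three standard facts.

\smallskip\noindent\emph{Coordinates} \cite[Appendix~B]{Len23}. The group law, and the maps between these coordinates and coordinates of the second kind, are polynomials of degree $O(1)$ with rational coefficients of height $\lesssim1$. We have $d_G(x,1)\lesssim1$ if and only if $|\log x|\lesssim1$. On such elements, $d_G(x,y)$ and $|\log x-\log y|$ agree up to a factor $\lesssim1$. By right-invariance it follows that if $x\Gamma$ and $y\Gamma$ are within $\rho\le1$ of each other, then
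\begin{equation}\label{eq:close}
y=ux\lambda\qquad\text{with }|\log u|\lesssim\rho,\quad\lambda\in\Gamma.
\end{equation}

\smallskip\noindent\emph{Finite covers} \cite[Lemma~2.5 and the proof of Lemma~C.1]{LSSa}. There is an integer $C_s\ge1$ with the following property. Call a positive integer $Q$ \emph{admissible} if $Q$ times each structure constant lies in $C_s\Z$. For such $Q$, the set $\Gamma_Q=\{x\in G\colon\log x\in Q\Z^d\}$ is a subgroup of $\Gamma$ with Mal'cev basis $QX_1,\ldots,QX_d$. Multiplying the denominators of the structure constants gives an admissible $Q\lesssim1$. For any admissible $Q\lesssim1$, both $G/\Gamma_Q$ and $G/G_s\Gamma_Q$ have size $p^{O(1)}$.

\smallskip\noindent\emph{Partitions of unity.} Let $1\ge\rho\gtrsim1$. Every point of $G/\Gamma$ has a representative with coordinates of the second kind in $[0,1)^d$, so there is a $\rho/4$-net $\{x_i\}$ with $\lesssim1$ points. The functions $\max(0,\rho/2-d_{G/\Gamma}(\cdot,x_i))$ have sum at least $\rho/4$. Dividing by this sum gives a \emph{partition of unity at scale $\rho$}: a family of $\lesssim1$ nonnegative functions with sum $1$, Lipschitz norms $\lesssim1$, and supports of diameter at most $\rho$.

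\smallskip
We also quote three deeper results. The first is the inverse theorem for the Gowers norms, together with its converse.

\begin{theorem}[{\cite[Theorem~1.2 and Appendix~B]{LSSb}}]\label{thm:inverse}
Let $s\ge1$, let $N$ be large, and let $f\colon[N]\to\mathbb C$ be $1$-bounded.
\begin{enumerate}
\item[(i)] If $\|f\|_{U^{s+1}[N]}\ge e^{-p}$, then $|\E_nf(n)\psi(n)|\gtrsim1$ for some nilsequence $\psi$ of degree $s$ and size $p^{O(1)}$.
\item[(ii)] If $|\E_nf(n)\psi(n)|\ge e^{-p}$ for some nilsequence $\psi$ of degree $s$ and size $p$, then $\|f\|_{U^{s+1}[N]}\gtrsim1$.
\end{enumerate}
\end{theorem}

The second is a consequence of Leng's equidistribution theorem \cite{Len23}. We state it after translating the interval.

\begin{theorem}[{\cite[Corollary~5.5]{LSSb}}]\label{thm:factor}
Let $N$ be large and let $\Phi(g(n)\Gamma)$ be a nilsequence of degree $s$ and size $p$. Let $G_*$ be a connected central subgroup whose Lie algebra is spanned by some of the $X_i$. Let $\chi\colon G_*\to\R$ be a nonzero homomorphism, given in this basis by integer coefficients of magnitude at most $e^p$, such that $\Phi(ty)=e(\chi(t))\Phi(y)$ for $t\in G_*$. Suppose that $I\subseteq[N]$ is an interval with
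\[\Big|\sum_{n\in I}\Phi(g(n)\Gamma)\Big|\ge e^{-p}N.\]
Then $g=\eps g'\gamma$ for polynomial sequences $\eps,g',\gamma$ with the following properties:
\begin{itemize}
\item $d_G(\eps(n),1)\lesssim1$ and $d_G(\eps(n),\eps(n'))\lesssim|n-n'|/N$ for $n,n'\in I$;
\item $g'$ takes values in a connected subgroup $G'$ with $\chi(G'\cap G_*)=0$, whose Lie algebra has a basis of vectors with rational coordinates of height $\lesssim1$;
\item each $\log\gamma(n)$ has rational coordinates with denominators $\lesssim1$.
\end{itemize}
\end{theorem}

The third is a recurrence theorem of Schmidt type, whose exponent depends polynomially on the dimension.

\begin{theorem}[{\cite[Lemma~2.1]{LSSc}}]\label{thm:schmidt}
Let $\psi$ be a nilsequence of degree $s$ and size $p$. For some $\kappa=p^{-O(1)}$, one can partition $[N]$ into at most $2N^{1-\kappa}$ arithmetic progressions, on each of which $\psi$ varies by $\lesssim N^{-\kappa}$.
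\end{theorem}

\section{Deferred proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:pet}]
Define the \emph{weight} of $P_1,\ldots,P_k$ to be $(w_b,\ldots,w_1)$, where $w_i$ is the number of distinct leading coefficients, in $\mathbb Q^m$, among the $P_j$ of degree exactly $i$. Weights are well-ordered lexicographically. We show by induction on the weight that $F\in\cF_s$ for some $s$ depending only on the weight and on $k$. This suffices, since only finitely many weights occur for given $k$ and $b$.

Factors for which $P_j$ is constant may be absorbed into $f_0$. If no factor remains, then $F\in\cF_0$. Otherwise suppose that $P_1$ has the least degree $i\ge1$. In the space $L^2(\mu)$ take $w=f_0$ and $v(n)=\prod_{j\ge1}T^{P_j(n)}f_j$. For each $h$,
\[\langle v(n+h),v(n)\rangle=\int\prod_{j\ge1}T^{P_j(n+h)-P_1(n)}f_j\cdot T^{P_j(n)-P_1(n)}f_j\,d\mu.\]
This has the form \eqref{eq:corr}, with at most $2k$ polynomials. The entries $w_b,\ldots,w_{i+1}$ of the weight are unchanged, and $w_i$ has dropped by one. So the new weight is smaller, and it is one of finitely many weights with entries at most $2k$. By induction these functions lie in a single class $\cF_s$ for all $h$, and hence $F\in\cF_{s+1}$.
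\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Take the factorization $g=\eps g'\gamma$ from Theorem~\ref{thm:factor}, and write $\mathfrak g'=\log G'$ and $\mathfrak g_i=\log G_i$.

\medskip\noindent\textbf{Step 1: Choice of $Q_*$.}
Since $\chi(G'\cap G_*)=0$, there is a linear functional $\ell$ on $\R^d$ which vanishes on $\mathfrak g'$ and satisfies $\ell(\log t)=\chi(t)$ for $t\in G_*$. By Cramer's rule we may take its coefficients to be rationals of height $\lesssim1$. Choose an admissible $Q_1\lesssim1$ with $\ell(Q_1\Z^d)\subseteq\Z$.

The map $n\mapsto\log\gamma(n)$ is a polynomial of degree at most $s$. By interpolation, its coefficients are rationals with a common denominator $\lesssim1$. Also, $\log(\gamma(n')^{-1}\gamma(n))$ is a polynomial in $n,n'$ which vanishes when $n=n'$. Hence there is a positive integer $Q_2\lesssim1$ such that, for all integers $n,n'$,
\begin{equation}\label{eq:rational}
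\operatorname{Ad}_{\gamma(n)}\Z^d\subseteq Q_2^{-1}\Z^d,\qquad\log(\gamma(n')^{-1}\gamma(n))\in(n-n')Q_2^{-1}\Z^d.
\end{equation}
We take $Q_*=Q_1Q_2$.

\medskip\noindent\textbf{Step 2: Reduction inside $G'$.}
We claim that every $x\in G'$ can be written as $x=y\mu$, where $y\in G'$, $|\log y|\lesssim1$, and $\mu\in\Gamma_{Q_1}$.

Take the reduced echelon basis of $\mathfrak g'$ and scale it to obtain a basis of vectors $Y_j\in Q_1\Z^d$ with $|Y_j|\lesssim1$. Each space $\mathfrak g'\cap\mathfrak g_i$ is spanned by a subset of this basis. For $i=1,\ldots,s$ in turn, write $\log x=\sum_jc_jY_j$ and multiply $x$ on the right by $\exp(-Y)\in G'\cap\Gamma_{Q_1}$, where
\[Y=\sum_{j\colon Y_j\in\mathfrak g_i\setminus\mathfrak g_{i+1}}\lfloor c_j\rfloor Y_j.\]
By the Baker--Campbell--Hausdorff formula, this changes $\log x$ by $-Y$ modulo $\mathfrak g'\cap\mathfrak g_{i+1}$. At the end all the $c_j$ lie in $[0,1)$, which proves the claim.

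\medskip\noindent\textbf{Step 3: Conclusion.}
Let $n,n',u,t,\lambda$ be as in the lemma. Since $t$ is central, we have
\[g'(n')=t\,u'g'(n)\lambda',\qquad\text{where }u'=\eps(n')^{-1}u\,\eps(n),\quad\lambda'=\gamma(n)\lambda\gamma(n')^{-1}.\]
The bounds on $\eps$ give $|\log u'|\lesssim\rho$. Since $n\equiv n'\pmod{Q^2}$, the second part of \eqref{eq:rational} gives $\lambda\gamma(n')^{-1}\gamma(n)\in\Gamma_Q$. The element $\lambda'$ is the conjugate of this by $\gamma(n)$, so the first part of \eqref{eq:rational} gives $\lambda'\in\Gamma_{Q_1}$.

Write $g'(n)=y\mu$ and $g'(n')=y'\mu'$ as in Step~2. Then
\[t^{-1}y^{-1}(u')^{-1}y'=\mu\lambda'(\mu')^{-1}\in\Gamma_{Q_1}.\]
Applying $\ell\circ\log$, and using again that $t$ is central, we obtain
\[\chi(t)\equiv\ell\big(\log(y^{-1}(u')^{-1}y')\big)\pmod1.\]
Finally, $|\log(y^{-1}(u')^{-1}y')-\log(y^{-1}y')|\lesssim\rho$, and $\ell$ vanishes at $\log(y^{-1}y')\in\mathfrak g'$. Hence $\|\chi(t)\|\lesssim\rho$.
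\end{proof}

\end{document}
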